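\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Qq}{\mathbb Q}\newcommand{\Zz}{\mathbb Z}\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}\newcommand{\Aa}{\mathbb A}\newcommand{\Ee}{\mathbb E}
\newcommand{\mcF}{\mathcal F}\newcommand{\mcW}{\mathcal W}\newcommand{\mcO}{\mathcal O}
\newcommand{\mcN}{\mathcal N}\newcommand{\mcV}{\mathcal V}\newcommand{\sfL}{\mathsf L}
\newcommand{\bn}{\mathbf n}\newcommand{\bl}{\mathbf l}\newcommand{\mfa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}\newcommand{\Nr}{\mathrm{Nr}\,}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\As}{As}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
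\numberwithin{equation}{section}

\begin{document}

\title[Flicker--Rallis periods and non-vanishing]{Flicker--Rallis Periods, Moments and Non-Vanishing of a Positive Proportion of Central $L$-values on $U(2,1)\times U(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an imaginary quadratic field and let $\pi'$ be a cuspidal representation of $U(1,1)$ coming from a classical newform. We consider Picard modular forms $\pi$ of fixed, sufficiently regular weight and of large prime level, with nebentypus and with fixed auxiliary ramification. We prove that for a positive proportion of them the degree twelve $L$-function $L(s,\pi_E\times\pi'_E)$ vanishes at the centre to the least order, zero or one, allowed by its root number. The same is proved for $U(m)\times U(n)$ whenever $m\ge 2n-1$. The proportion is an unweighted one. The main step is an asymptotic formula, with a power saving, for the moments of total degree at most $m+1$ over these families on $U(m)$.
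\end{abstract}

\maketitle

\section{\bf Introduction}

In a natural family of self-dual $L$-functions one expects the order of vanishing at $s=1/2$ to be, almost always, $0$ or $1$ according to the root number. A first moment can show that this happens for some members. To show that it happens for a positive proportion, one usually needs the second moment too, with an error term small enough to accommodate a mollifier. For modular forms of large prime level, Duke's theorem \cite{Duk} was brought to this strength by Iwaniec--Sarnak \cite{IS} and Kowalski--Michel \cite{KM}. Rankin--Selberg $L$-functions of degree four were treated in \cite{KMV}.

Michel, Ramakrishnan and Yang \cite{MRY} took up the problem for the degree twelve $L$-functions $L(s,\pi_E\times\pi_E')$ of $U(2,1)\times U(1,1)$. They evaluated a first moment, and deduced that $\gg (kN)^\delta$ central values are non-zero in a family of size $(kN)^3$, for a small $\delta>0$. Two things separate this from a positive proportion. One is the second moment, which has degree $24$. The other, stressed in \cite{MRY}, is that trace formulae weight each $\pi$ by the inverse of an adjoint $L$-value for which no good lower bound is known. In this paper we deal with both, for families of prime level on unitary groups of any rank.

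\subsection{The main assumptions}\label{assumptions}
Let $E$ be an imaginary quadratic field with discriminant $D_E$ and quadratic character $\eta$. Write $\As^+$ for the Asai representation and $\As^-=\As^+\otimes\eta$. A cuspidal representation of $\GL_n(\Aa_E)$ is \emph{conjugate orthogonal} (resp.\ \emph{conjugate symplectic}) if its $L$-function for $\As^+$ (resp.\ $\As^-$) has a pole at $s=1$. Up to a fixed twist, these are the cuspidal base changes from $U(n)$.

We fix $m\ge2$ and a finite set $S$ of places of $\Qq$ containing $\infty$, the primes dividing $D_E$, and at least one split prime. For $v\in S$ we fix a representation $\Pi_v^\circ$ of $\GL_m(E_v)$ as follows.
\begin{itemize}
\item[--] $\Pi^\circ_\infty=\boxplus_{i=1}^m(z/\bar z)^{a_i}$ for integers $a_i$ with
\begin{equation}\label{gap}
\kappa:=\min_i(a_i-a_{i+1})\ge\kappa(m),
\end{equation}
where $\kappa(m)>0$ is a constant depending only on $m$.
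\item[--] If $p$ is not split, $\Pi_p^\circ$ is an isobaric sum of pairwise inertially inequivalent supercuspidal representations of groups $\GL_d(E_p)$, each distinguished by $\GL_d(\Qq_p)$. An example is a sum of $m$ characters of $E_p^\times/\Qq_p^\times$ with distinct restrictions to the units.
\item[--] If $p$ is split, $\Pi^\circ_p=\varrho_p\otimes\tilde\varrho_p$ with $\varrho_p$ unitary supercuspidal.
\end{itemize}
For a prime $q\notin S$, split or inert, let $\mcF(q)$ be the set of conjugate orthogonal cuspidal representations $\Pi$ of $\GL_m(\Aa_E)$ such that
\begin{itemize}
\item[--] $\Pi_v\simeq\Pi_v^\circ$ for $v\in S$, up to an unramified twist if $v$ is split;
\item[--] the conductor of $\Pi$ away from $S$ is $q\mcO_E$.
\end{itemize}
The central character is allowed to vary. We call $\Sigma$ \emph{admissible of degree $n$} if it is a tempered conjugate symplectic cuspidal representation of $\GL_n(\Aa_E)$, unramified outside $S$, and $n<m$. The root number $\eps(\Sigma)=\pm1$ of $L(s,\Pi\times\Sigma)$ is then the same for all $\Pi\in\mcF(q)$ (see \S\ref{secL}).

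\subsection{Quantitative non-vanishing}

\begin{thm}\label{thmA}
Let $\Sigma_1,\dots,\Sigma_r$ be distinct admissible representations whose degrees satisfy $2(n_1+\dots+n_r)\le m+1$. There is $c>0$ such that, for every sufficiently large prime $q$, one has $|\mcF(q)|\asymp q^m$ and
\[
\Big|\Big\{\Pi\in\mcF(q):\ \ord_{s=1/2}L(s,\Pi\times\Sigma_i)=\frac{1-\eps(\Sigma_i)}2\ \text{ for all } i\Big\}\Big|\ge c\,|\mcF(q)|.
\]
\end{thm}

The pair $U(2,1)\times U(1,1)$ lies exactly on the boundary of this range. For $m=3$, by Rogawski \cite[Ch.~13]{Rog}, each member of $\mcF(q)$ is the base change $\pi_E$ of a cuspidal representation $\pi$ of the quasi-split group $U(2,1)$, and $\pi_\infty$ may be taken in the holomorphic discrete series.

\begin{thm}\label{thmPicard}
Let $m=3$. Let $\pi'_E$ be the base change to $E$ of a holomorphic newform of even weight $k\ge2$ and trivial character, whose level is divisible only by split primes in $S$. Put $t=|\{i:|a_i|<k/2\}|$. For every sufficiently large prime $q$, a positive proportion of the $\asymp q^3$ representations $\pi_E\in\mcF(q)$ satisfy
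\[
L(1/2,\pi_E\times\pi'_E)\neq0\quad\text{if $t$ is even},\qquad
\ord_{s=1/2}L(s,\pi_E\times\pi'_E)=1\quad\text{if $t$ is odd}.
\]
\end{thm}

\begin{remark}
The discrete series used in \cite{MRY} has infinitesimal character $(k/2,-1,1-k/2)$. It satisfies \eqref{gap} for large $k$, and has $t=2$. Our family has the same size in the level as theirs, but it is a different one: they impose the Steinberg representation at the varying prime and a trivial central character. We do not treat that family, the weight aspect, or the pairs $U(n+1)\times U(n)$ with $n\ge3$.
\end{remark}

\subsection{Moments of central values}
Theorem \ref{thmA} rests on the following formula, which has the shape predicted by the recipe of \cite{CFKRS}. Given admissible $\Sigma_1,\dots,\Sigma_r$, put
\[
Z(s)=A(s)\prod_iL^S(1+2s_i,\Sigma_i,\As^+)\prod_{i<j}L^S(1+s_i+s_j,\Sigma_i\times\tilde\Sigma_j).
\]
Here $A(s)=1$ if $\sum n_i\le m$, and $A(s)=L^S(m+1+2\sum n_is_i,\eta^{m+1})^{-1}$ if $\sum n_i=m+1$. Define $\gamma_i$ by the functional equation
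\[
L^S(1/2+s,\Pi\times\Sigma_i)=\gamma_i(s)L^S(1/2-s,\Pi\times\Sigma_i).
\]
We call the shifts $\alpha_1,\dots,\alpha_r\in\Cc$ \emph{separated} if $\alpha_i\ll1/\log q$ and $|\alpha_i\pm\alpha_j|\gg1/\log q$ for $i\ne j$.

\begin{thm}\label{thmB}
There are positive weights $\omega_\Pi\asymp q^{-m}L^S(1,\Pi,\As^-)^{-1}$ with the following property. If $\Sigma_1,\dots,\Sigma_r$ are admissible, not necessarily distinct, with $n_1+\dots+n_r\le m+1$, then for separated shifts
\[
\sum_{\Pi\in\mcF(q)}\omega_\Pi\prod_{i}L^S(1/2+\alpha_i,\Pi\times\Sigma_i)
=\sum_{e\in\{\pm1\}^r}Z(e_1\alpha_1,\dots,e_r\alpha_r)\prod_{e_i=-1}\gamma_i(\alpha_i)+O(q^{-1/11}).
\]
\end{thm}

A version twisted by Hecke eigenvalues is Theorem \ref{twisted}. Moments of central values and derivatives follow by Cauchy's formula. For instance, let $m=3$ and let $\Sigma_1\not\simeq\Sigma_2$ have degree $2$ and sign $+1$. Then the average of $L^S(1/2,\Pi\times\Sigma_1)L^S(1/2,\Pi\times\Sigma_2)$ tends to $4Z(0,0)\neq0$. This gives, in our family, the simultaneous non-vanishing anticipated in the introduction of \cite{MRY}.

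\subsection{Relations to other works on moments and periods}
Apart from \cite{MRY}, the closest results for unitary groups are the first moments of Nelson--Venkatesh \cite{NV} and Nelson \cite{Nel1}. For families on $\GL_m$ with no self-duality condition, the Rankin--Selberg period is linear in the $L$-value, so second moments are more accessible; see \cite{Yan,JN2,DJN}, and \cite{WW} for mollification on $\GL_3$. On a unitary group the Bessel period is a square root of the $L$-value, and a second moment is a fourth moment of periods. We therefore work on $\GL_m$ over $E$ and cut out the family by the Flicker--Rallis period \cite{Fli}.

Several of our tools are borrowed. Moments are studied through a fixed automorphic form on $\GL_{m+1}$ in the reciprocity formula of Jana--Nunes \cite{JN1}, and wave packets of Eisenstein series are used for a similar purpose by Nelson \cite{Nel2}. Approximate functional equations whose kernel vanishes at unwanted poles appear in Young \cite{You}. Our mollified moments are computed through ratios, as in Conrey--Snaith \cite{CS}. The removal of harmonic weights goes back to \cite{KM}. The argument there needs analytic information on the adjoint $L$-function which is missing in higher rank, and we use positivity instead.

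\subsection{Idea of Proofs and Structure of the Paper}
A product of $L$-functions of total degree $m+1$ is a Dirichlet polynomial of length $X\approx q^{m+1}$. Its coefficients are the Whittaker coefficients of a wave packet $\Phi$ of Eisenstein series on $\GL_{m+1}(\Aa_E)$. Its average over $\mcF(q)$ is the integral over $\GL_m(\Qq)\backslash\GL_m(\Aa)$ of a sum of unipotent translates of $\Phi$.

The first point is that these translates can be taken in $\GL_{m+1}(\Qq_q)$, so that only the restriction of $\Phi$ to $\GL_{m+1}(\Aa)$ intervenes. We expand this restriction in a Fourier series along the last column. The zero frequency gives the main term. The other frequencies must be divisible by $q$, and by Siegel's mean value theorem there are on average only $X^{1/2}q^{-m}\approx q^{-(m-1)/2}$ of them. So no cancellation is needed as long as $\Phi$ is bounded.

The second point concerns the case when $\Phi$ is large, which occurs when the lengths of the factors are unbalanced. Then a comparison of covolumes shows that the non-zero frequencies essentially do not occur.

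Sections \ref{secRTF}--\ref{secGeo} set up the trace formula, and Section \ref{secOff} contains the estimate just described. Theorem \ref{thmB} is proved in Section \ref{secMoments}, and Theorems \ref{thmA} and \ref{thmPicard} in Section \ref{secMoll}. The Appendix constructs the local sections used to define $\Phi$.

\section{\bf Notations}

Implied constants may depend on all the fixed data. Exponents written $O(1)$ depend only on $m$. In contour integrals, $ds$ includes the factor $(2\pi i)^{-1}$ for each variable. We fix a small $\vartheta=\vartheta(m)\in(0,1/11)$, whose size is decided in Proposition \ref{key}. The constant $\kappa(m)$ is chosen afterwards.

\subsection{Groups}
Write $G_k=\GL_k$, and let $N_k$ be its upper triangular unipotent subgroup. Let $P_k$ be the stabilizer of the row vector $e_k=(0,\dots,0,1)$. Put $G=G_m$ and $N=N_m$, and let $\delta$ be the modular character of the Borel subgroup of $G$ over $E$. We embed $G$ in $G_{m+1}$ in the upper left corner, and set $u(x)=\left(\begin{smallmatrix}1_m&x\\&1\end{smallmatrix}\right)$. Put $[G]=G(\Qq)\backslash G(\Aa)$, and let $\|\cdot\|$ be the usual height on $G(\Aa_E)$.

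Let $\psi_\Qq$ be the standard character of $\Aa/\Qq$ and $\psi(z)=\psi_\Qq((z-\bar z)/\sqrt{D_E})$. This character of $\Aa_E/E$ is unramified and \emph{trivial on $\Aa$}. It defines a generic character of each $N_k(\Aa_E)$. Outside $S$, groups of integral points have volume one.

\subsection{$L$-functions}\label{secL}
We use the following standard facts about tempered cuspidal representations with central character trivial on $\Rr_{>0}$ (see \cite{Sha,Fli,FZ,GS}).
\begin{itemize}
\item[--] $L^S(s,\Sigma\times\tilde\Sigma')$ is entire, except for a simple pole at $s=1$ when $\Sigma\simeq\Sigma'$.
\item[--] If $\Sigma$ is conjugate self-dual, $L^S(s,\Sigma\times\tilde\Sigma)=L^S(s,\Sigma,\As^+)L^S(s,\Sigma,\As^-)$, and both factors are holomorphic for $\Re s\ge3/4$, $s\ne1$.
\item[--] None of these functions vanishes at $s=1$. In vertical strips, away from the poles, they are bounded polynomially in $|s|$ and in the conductors.
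\end{itemize}
Each $\Pi\in\mcF(q)$ has a regular algebraic conjugate self-dual twist, so it is tempered \cite{Car}.

Let $\Sigma$ be admissible of degree $n$ and let $\Pi\in\mcF(q)$. At split $p\in S$ the local $L$-factor of $\Pi\times\Sigma$ is $1$, and the local conductor does not depend on $\Pi$. Since $\psi$ is trivial on $\Aa$, every split prime contributes $1$ to the root number. A non-split prime $p$ at which $\Sigma$ is unramified contributes
\begin{equation}\label{localsign}
\eps(1/2,\Pi_p,\psi)^n\,\xi_p(\varpi)^{a(\Pi_p)}=\xi_p(\varpi)^{a(\Pi_p)}.
\end{equation}
Here $\xi$ is the central character of $\Sigma$ and $a(\Pi_p)$ is the conductor exponent; the equality holds because $\Pi_p$ is distinguished \cite{MO}. Hence there are a constant $C_\Sigma$ and a sign $\eps(\Sigma)$, independent of $\Pi\in\mcF(q)$, such that with
\[
\Gamma_\Sigma(s)=(C_\Sigma q^{n})^{s}\prod_{v\in S}L(1/2+s,\Pi_v^\circ\times\Sigma_v)
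\]
the entire function $\Gamma_\Sigma(s)L^S(1/2+s,\Pi\times\Sigma)$ is multiplied by $\eps(\Sigma)$ under $s\mapsto-s$. In particular
\begin{equation}\label{gamma}
\gamma_i(s)=\eps(\Sigma_i)\,\Gamma_{\Sigma_i}(-s)/\Gamma_{\Sigma_i}(s)=\eps(\Sigma_i)\,q^{-2n_is}(1+O(|s|))\qquad(|s|\le1/4).
\end{equation}

\subsection{Dirichlet polynomials}
An \emph{index} $\bn=(\lambda_w)_w$ assigns to each place $w$ of $E$ outside $S$ a partition with at most $m$ parts, empty for almost all $w$. Its norm is $|\bn|=\prod_w(\Nr w)^{\deg\lambda_w}$, and its conjugate is $\bar\bn=(\lambda_{\bar w})_w$. Let $\chi_\bn=\prod_ws_{\lambda_w}(t_w)$ be the corresponding product of Schur polynomials in independent $m$-tuples of variables $t_w$. Its value at $t_w=(1,\dots,1)$ is $\dim\bn\ll_\epsilon|\bn|^\epsilon$.

For $D=\sum d_\bn\chi_\bn$ put
\[
\Ee(D)=\sum_{\bn=\bar\bn}d_\bn,\qquad \|D\|=\sum_\bn|d_\bn|\dim\bn,\qquad
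\|D\|_q=\sum_\bn|d_\bn|\dim\bn\cdot(|\bn|,q^\infty)^{1/2}.
\]
Both norms are submultiplicative. For $\Pi\in\mcF(q)$ we define $D(\Pi)$ by taking for $t_w$ the reciprocal roots of $L(s,\Pi_w)$, completed by a zero if $w\mid q$. Then $|D(\Pi)|\le\|D\|$ and $|\Ee(D)|\le\|D\|$.

For $\Sigma$ with Satake parameters $u_w$, let
\[
\sfL(s,\Sigma)=\prod_w\det\big(1-(\Nr w)^{-1/2-s}\,t_w\otimes u_w\big)^{-1}=\sum_\mfa \frac{b_\Sigma(\mfa)}{\Nr\mfa^{1/2+s}} .
\]
Its value at $\Pi$ is $L^S(1/2+s,\Pi\times\Sigma)$.

\begin{lemma}\label{euler}
Let the $\Sigma_i$ be admissible and let $e_i=\pm1$. For $\Re s_i$ large,
\[
\Ee\Big(\chi_\bl\prod_i\sfL(s_i,\Sigma_i)^{e_i}\Big)=A_\bl(s)\prod_iL^S(1+2s_i,\Sigma_i,\As^{e_i})\prod_{i<j}L^S(1+s_i+s_j,\Sigma_i\times\tilde\Sigma_j)^{e_ie_j},
\]
where $A_\bl(s)$ is holomorphic and $O_\epsilon(|\bl|^\epsilon)$ for $\Re s_i\ge-1/10$. If $\chi_\bl=1$, all $e_i=1$ and $\sum n_i\le m+1$, the expression equals $Z(s)$.
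\end{lemma}
\begin{proof}
The left side is an Euler product over $p\notin S$, and its factors converge absolutely for $\Re s_i>-1/2$. Let $\Re s_i\ge-1/10$ and $p\nmid|\bl|$. Up to $O(p^{-8/5})$, the factor at $p$ is
\[
1+\sum_{i,j}e_ie_j\frac{\operatorname{tr}u_{i,w}\operatorname{tr}u_{j,\bar w}}{p^{1+s_i+s_j}}\quad(p=w\bar w),\qquad
1+\sum_ie_i\frac{\operatorname{tr}u_{i,p}}{p^{1+2s_i}}\quad(p\text{ inert}).
\]
The product of $L$-functions has the same expansion. At $p\mid|\bl|$ the quotient of the two factors is $O(\dim\bl_p)$. This proves the first claim.

The second claim is the unramified computation of \cite{Fli}: one applies Cauchy's identity at split primes and Littlewood's at inert primes. When $\sum n_i=m+1$, the absence of partitions with $m+1$ parts produces the factor $A(s)$.
\end{proof}

When all $e_i=1$ we write $Z_\bl(s)$ for the expression in the lemma.

\section{\bf A Relative Trace Formula on $\GL_m$ over $E$}\label{secRTF}

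Let $\mcW=\otimes_v\mcW_v$ be a smooth function on $G(\Aa_E)$ which is left $(N(\Aa_E),\psi)$-equivariant and compactly supported modulo $N(\Aa_E)$. Put
\[
F_\mcW(g)=\sum_{\gamma\in N(E)\backslash G(E)}\mcW(\gamma g),\qquad I(\mcW)=\int_{[G]}F_\mcW(h)\,dh .
\]
The function $F_\mcW$ has compact support modulo $G(E)$, so the integral converges.

Let $\pi$ be a unitary generic representation of $G(E_v)$. We give its $\psi^{-1}$-Whittaker model the inner product of $L^2(N(E_v)\backslash P_m(E_v))$, and set
\[
\ell_v(W)=\int_{N(\Qq_v)\backslash P_m(\Qq_v)}W,\qquad
J_v(\pi,\mcW_v)=\sum_W\overline{\ell_v(W)}\int_{N(E_v)\backslash G(E_v)}\mcW_v\,W,
\]
the sum being over an orthonormal basis.

Suppose that $F_\mcW$ is cuspidal, and that $\mcW_v$ is spherical outside $S'=S\cup\{q\}$. After integrating over the central $\Rr_{>0}$, we expand $F_\mcW$ in cusp forms and obtain $I(\mcW)=\sum_\Pi I_\Pi(\mcW)$. By the factorization of the Flicker--Rallis period and of the Petersson norm (\cite{Fli}, \cite[\S3]{Zha}), $I_\Pi(\mcW)=0$ unless $\Pi$ is conjugate orthogonal, and then
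\begin{equation}\label{factor}
I_\Pi(\mcW)=\frac{c_{S'}}{L^{S'}(1,\Pi,\As^-)}\prod_{v\in S'}J_v(\Pi_v,\mcW_v)\prod_{v\notin S'}\int_{N(E_v)\backslash G(E_v)}\mcW_vW_v^0 .
\end{equation}
Here $W_v^0$ is the spherical Whittaker function of $\Pi_v$ with $W_v^0(1)=1$. The constant $c_{S'}>0$ does not depend on $\Pi$, and equals $c_S(1+O(1/q))$ for a constant $c_S>0$.

We also need a local counterpart, due to Beuzart-Plessis (\cite[\S1.1 and \S3]{BP}; it is the main step towards his Plancherel formula). For $v$ non-split,
\begin{equation}\label{planch}
\int_{N(\Qq_v)\backslash G(\Qq_v)}\mcW_v=\int J_v(\pi,\mcW_v)\,d\nu_v(\pi),
\end{equation}
and the right side converges absolutely. The measure $\nu_v$ is supported on tempered conjugate self-dual representations. It has a non-zero atom at each representation whose parameter is a sum of distinct irreducible conjugate orthogonal ones, and in particular at $\Pi_v^\circ$.

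\section{\bf Choice of Local and Global Data}\label{secData}

We write $(\mcW*f)(g)=\int\mcW(gy^{-1})f(y)\,dy$. As $\mcW_v$ varies, the vectors $\sum_W(\int\mcW_vW)\overline W$ fill a non-zero invariant subspace. Since $\ell_v\neq0$, the form $J_v(\pi,\cdot)$ is not identically zero.

\subsection{The finite places in $S$}
Let $p\in S$ be split. Take a Whittaker function $W$ of $\varrho_p$ with $W(1)\ne0$, let $W_1$ be its restriction to $|\det g|=1$, and put $\mcW_p=\overline{W_1}\otimes W_1$. On conjugate self-dual representations, $J_p(\pi,\mcW_p)$ is a positive constant if $\pi$ is an unramified twist of $\Pi_p^\circ$, and is zero otherwise. The integral of $\mcW_p$ over $N(\Qq_p)\backslash G(\Qq_p)$ is positive. This choice makes $F_\mcW$ cuspidal.

Let $p\in S$ be non-split. The supercuspidal summands of $\Pi_p^\circ$ are inertially inequivalent, so its Bernstein component contains only finitely many conjugate self-dual irreducible representations. Using the Bernstein centre, we choose $\mcW_p$ with $J_p(\Pi_p^\circ,\mcW_p)\ne0$ and $J_p(\pi,\mcW_p)=0$ for all other conjugate self-dual $\pi$.

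\subsection{The archimedean place}
Here we isolate $\Pi_\infty^\circ$ only up to a power of $q$. Let $K=U(m)$. Fix $\mcW^0_\infty$ and a $K$-finite $f'\in C_c^\infty(G(\Cc))$ with $J_\infty(\Pi_\infty^\circ,\mcW_\infty^0*f')\neq0$.

\begin{lemma}\label{isolate}
There are $f$ and $f_q$ in $C_c^\infty(G(\Cc))$, with $f$ independent of $q$, and scalars $\mu_q(\pi)$, such that $\pi(f_q)=\mu_q(\pi)\pi(f)$ for all irreducible $\pi$ and:
\begin{enumerate}
\item $\mu_q(\Pi_\infty^\circ)=1$ and $J_\infty(\Pi_\infty^\circ,\mcW^0_\infty*f)\ne0$;
\item $\mu_q(\pi)\ll q^{-\vartheta(\kappa/2-O(1))}$ if $\pi\not\simeq\Pi_\infty^\circ$ is unitary, generic and conjugate self-dual, and $\pi(f)\ne0$;
\item $f_q$ is supported on $\|y\|\ll q^{O(1)\vartheta}$, and $\|f_q\|_1\ll q^{O(1)\vartheta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A generic $\pi$ is induced from characters $z^{\nu_i}\bar z^{\nu_i-k_i}$, with $\nu\in\Cc^m$ and $k\in\Zz^m$. Its infinitesimal character is $(\nu,\nu-k)$ modulo $\mathfrak S_m\times\mathfrak S_m$, and that of $\Pi_\infty^\circ$ is $(a,-a)$. We have $\Re\nu=k/2$ if $\pi$ is tempered, and $|\Re\nu_i-k_i/2|<1/2$ if it is unitary. If $\pi$ is conjugate self-dual, then $\nu+\sigma\nu=k$ for some $\sigma\in\mathfrak S_m$ with $\sigma^2=1$.

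The condition $\pi(f')\ne0$ confines $k$ to a finite set. For these $k$ consider the affine spaces
\[
\mathcal T_k=\{(\nu,\nu-k):\nu\in\Cc^m\},\qquad \mathcal C_{k,\sigma}=\{(\nu,\nu-k):\nu+\sigma\nu=k\}.
\]
Some invariant polynomial equals $1$ at $(a,-a)$ and vanishes on each of these spaces which misses the orbit of $(a,-a)$. Let $f$ be obtained from $f'$ by applying the corresponding central differential operator.

Let $\rho=(\frac{m-1}2,\dots,\frac{1-m}2)$ and put
\[
\mu_q(\pi)=\sum_{\tau\in\mathfrak S_m}q^{\vartheta\langle\tau\nu,\rho\rangle}\Big/\sum_{\tau\in\mathfrak S_m}q^{\vartheta\langle\tau a,\rho\rangle}.
\]
This is the Laplace transform of an invariant measure supported in a ball of radius $O(1)\vartheta\log q$. Arthur's multiplier theorem \cite[Thm.~III.4.2]{Art} gives $f_q$ with $\pi(f_q)=\mu_q(\pi)\pi(f)$ and with the support stated in (3). Part (1) is clear.

If $\pi$ is tempered and $\pi(f)\neq0$, then $\mathcal T_k$ meets the orbit of $(a,-a)$. So $\Re\nu=k/2$ is the midpoint of two permutations of $a$, and $|\mu_q(\pi)|\le m!$. The Plancherel formula for $G(\Cc)$ gives $\|f_q\|_2\ll1$, and (3) follows by Cauchy--Schwarz.

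If $\pi$ is as in (2), then $k=\tau a+\sigma\tau a$ for some $\tau$. The case $\sigma=1$ gives $\pi\simeq\Pi^\circ_\infty$. So $k/2$ is the midpoint of two \emph{distinct} permutations of $a$. Since $\langle\tau'a,\rho\rangle\le\langle a,\rho\rangle-\kappa$ for every $\tau'\ne1$, part (2) follows.
\end{proof}

We take $\mcW_\infty=\mcW_\infty^0*f_q$, and put $\mcW_S=\otimes_{v\in S}\mcW_v$.

\subsection{The global test function}
Let $D=\sum d_\bn\chi_\bn$ be supported on $|\bn|<q^{2m}$. Let $\varpi^\bn$ be the diagonal matrix with components $\varpi_w^{\lambda_w}$. Define a spherical $\psi$-equivariant function $\mcW^S_D$ outside $S$ by
\[
\mcW_D^S(\varpi^\bn)=d_\bn\,\delta^{1/2}(\varpi^\bn),
\]
and by zero on the remaining double cosets. Put $\mcW_D=\mcW_S\otimes\mcW_D^S$. Our test function is
\[
\mcW_{D,q}(g)=\mcW_D(g)\cdot\mathbf 1\big[e_mg_q\in\Zz_q^m+q\mcO_{E,q}^m\big].
\]
It is a finite sum of factorable functions.

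\section{\bf The Spectral Side}

\begin{prop}\label{spec}
If $\kappa(m)$ is large enough in terms of $m$ and $\vartheta$, then
\[
I(\mcW_{D,q})=c_1q^{-m}\sum_{\Pi\in\mcF(q)}\frac{c_q(\Pi)}{L^S(1,\Pi,\As^-)}D(\Pi)+O(q^{-m}\|D\|_q).
\]
Here $c_1\ne0$ is a constant, and $c_q(\Pi)=1+O(1/q)$ is positive and independent of $D$.
\end{prop}
\begin{proof}
\emph{The other archimedean components.} Let $\mcW'$ be $\mcW_{D,q}$ with $f_q$ replaced by $f$, so that $I_\Pi(\mcW_{D,q})=\mu_q(\Pi_\infty)I_\Pi(\mcW')$. The function $F_{\mcW'}$ has level $O(q)$, and its Sobolev norms are $\ll q^{O(1)}\|D\|$. Multiply its $\Pi$-components by arbitrary scalars of modulus one. The result is again cuspidal, with the same level and the same Sobolev norms.

The sup norm of such a function is at most $q^{O(1)}$ times a Sobolev norm. This follows from Sobolev's inequality and the usual proof of rapid decay, in which the level enters only through the diameter $O(q)$ of the unipotent quotients. Hence $\sum_\Pi|I_\Pi(\mcW')|\ll q^{O(1)}\|D\|$. By Lemma \ref{isolate}(2) and \eqref{gap}, the $\Pi$ with $\Pi_\infty\not\simeq\Pi_\infty^\circ$ contribute $O(q^{-m}\|D\|)$.

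For the remaining $\Pi$, the product $\prod_{v\in S}J_v$ in \eqref{factor} is a non-zero constant if $\Pi$ satisfies the conditions at $S$ of \S\ref{assumptions}, and is zero otherwise. By Shintani's formula, the integrals outside $S'$ evaluate $D$ at the Satake parameters.

\emph{The place $q$.} On the support of $\mcW_D$ the vector $e_mg_q$ is integral. It is not divisible by $q$, because $|\bn|<q^{2m}$. So our condition says that it is congruent modulo $q$ to one of the $q^m-1$ non-zero vectors of $\mathbb F_q^m$. The period is $G(\Zz_q)$-invariant, so we may replace the indicator function by $(q^m-1)\mathbf 1[e_mg_q\equiv e_m]$. The test function is then invariant under
\[
K_1(q)=\{k\in G(\mcO_{E,q}):e_mk\equiv e_m\bmod q\},
\]
and only $\Pi$ of conductor $1$ or $q\mcO_E$ away from $S$ occur.

Let $W$ be a $K_1(q)$-fixed Whittaker function of $\Pi_q$. Let $\bn$ run over the indices supported above $q$ whose partitions have fewer than $m$ parts, and write $W(\varpi^\bn)=\delta^{1/2}(\varpi^\bn)c_\bn$. Then
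\[
\|W\|^2=\sum_\bn\frac{|c_\bn|^2}{|\bn|},\qquad \ell_q(W)=\sum_{\bn=\bar\bn}\frac{c_\bn}{|\bn|^{1/2}} .
\]
The local integral of $W$ against the test function attached to $\chi_\bn$ is $(q^m-1)\operatorname{vol}(K_1(q))\,c_\bn$, and it is zero for the other indices above $q$. Note that $(q^m-1)\operatorname{vol}(K_1(q))=q^{-m}(1+O(1/q))$.

If $\Pi\in\mcF(q)$, there is one such $W$ up to scalars, and it has $c_\bn=\chi_\bn(\Pi)$ by \cite{Mat}. Moreover $\chi_\bn(\Pi)=0$ if a partition above $q$ has $m$ parts. Both $\|W\|^2$ and $\ell_q(W)$ are real and equal to $1+O(1/q)$. This gives the main term.

The $\Pi$ unramified at $q$ form a finite set independent of $q$. They are tempered, and their $K_1(q)$-fixed spaces have dimension at most $m^2$. A unit vector has $|c_\bn|\le|\bn|^{1/2}$, so it remains to show that $\ell_q(W)\ll1$.

At a place $w\mid q$, Reeder's basis of oldforms \cite{Ree} shows that $c_\lambda=\sum_{j<m}b_j\,s_{\lambda/(1^j)}(t_w)$ for some scalars $b_j$. The bound on $c_{(1^j)}$ gives inductively $b_j\ll(\Nr w)^{j/2}$. Hence $\sum_\lambda|c_\lambda|(\Nr w)^{-\deg\lambda/2}\ll1$, as required. These $\Pi$ therefore contribute $O(q^{-m}\|D\|_q)$.
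\end{proof}

\section{\bf The Geometric Side}\label{secGeo}

\subsection{A basic decomposition}
Extend $\mcW_D$ to $P_{m+1}(\Aa_E)$ by $\mcW_D(u(x)g)=\psi(e_mx)\mcW_D(g)$, and set
\[
\Phi_D(p)=\sum_{\gamma\in N(E)\backslash G(E)}\mcW_D(\gamma p).
\]
For $z\in\mcO_{E,q}^m$, the average of $\psi_q(zb/q)$ over $b\in(\Zz/q\Zz)^m$ is the indicator function of $\Zz_q^m+q\mcO_{E,q}^m$. Placing $u(b/q)$ at $q$, we get
\[
F_{\mcW_{D,q}}(g)=q^{-m}\sum_{b\in(\Zz/q\Zz)^m}\Phi_D(g\,u(b/q)).
\]
For $h\in G(\Aa)$ and $\xi\in\Qq^m$ put
\[
c_D(\xi,h)=\int_{(\Aa/\Qq)^m}\Phi_D(u(x)h)\,\psi_\Qq(-\xi x)\,dx .
\]
The average over $b$ retains the frequencies with $\xi h_q\in q\Zz_q^m$. Therefore
\begin{equation}\label{geom}
I(\mcW_{D,q})=\int_{[G]}c_D(0,h)\,dh+\mcO(D),\qquad
\mcO(D)=\int_{[G]}\sum_{\substack{\xi\neq0\\ \xi h_q\in q\Zz_q^m}}c_D(\xi,h)\,dh .
\end{equation}

\subsection{The identity contribution}
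\begin{prop}\label{identity}
There is a constant $c_2\ne0$ such that
\[
\int_{[G]}c_D(0,h)\,dh=c_2\,\Ee(D)+O(q^{-m}\|D\|).
\]
\end{prop}
\begin{proof}
We follow the unfolding of \cite{Fli}. Put $\Phi_k(g)=\sum_{\gamma\in N_k(E)\backslash G_k(E)}\mcW_D(\gamma g)$, so that $\Phi_m=\Phi_D$ and $\Phi_0=\mcW_D$. Integrate $\Phi_k$ over the unipotent column $(\Aa/\Qq)^k$ of $G_{k+1}$. This retains the $\gamma$ with $e_k\gamma\in\Qq^k$, and yields
\[
\sum_{\gamma\in P_k(\Qq)\backslash G_k(\Qq)}\Phi_{k-1}(\gamma g).
\]
Applying this for $k=m,\dots,1$, we find
\[
\int_{[G]}c_D(0,h)\,dh=\int_{N(\Aa)\backslash G(\Aa)}\mcW_D(h)\,dh .
\]
Every integrand in this computation has compact support.

On matrices over $\Qq_p$, the character $\delta^{1/2}$ is the modular character of the Borel subgroup of $G(\Qq_p)$. So the places outside $S$ give $\Ee(D)$. By \eqref{planch} and Section \ref{secData}, each finite place of $S$ gives a non-zero constant, and $\infty$ gives a non-zero constant plus $O(q^{-m})$.
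\end{proof}

Define
\[
\omega_\Pi=\frac{c_1}{c_2}\cdot\frac{c_q(\Pi)}{q^mL^S(1,\Pi,\As^-)} .
\]
Propositions \ref{spec} and \ref{identity} give, for $D$ supported on $|\bn|<q^{2m}$,
\begin{equation}\label{RTF}
\sum_{\Pi\in\mcF(q)}\omega_\Pi D(\Pi)=\Ee(D)+c_2^{-1}\mcO(D)+O(q^{-m}\|D\|_q).
\end{equation}

\section{\bf Bounds for the Non-Zero Frequencies}\label{secOff}

In this section $\Sigma_1,\dots,\Sigma_r$ are arbitrary tempered cuspidal representations of degrees $n_i$, unramified outside $S$, with central characters trivial on $\Rr_{>0}$. Let $V$ be a smooth function supported in $[1/2,2]^r$. We assume that its Mellin transform satisfies
\begin{equation}\label{vanish}
\tilde V(s)=0\quad\text{on the hyperplane $s_i=s_j$, whenever $i\neq j$ and $\Sigma_i\simeq\Sigma_j$}.
\end{equation}
For $X_i\ge1/2$ put $X=\prod X_i$, $Y_i=X_i^{1/n_i}$, and
\[
D=\sum_{\mfa_1,\dots,\mfa_r}V\Big(\frac{\Nr\mfa_1}{X_1},\dots,\frac{\Nr\mfa_r}{X_r}\Big)\prod_i\frac{b_{\Sigma_i}(\mfa_i)}{\Nr\mfa_i^{1/2}}
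=\int\tilde V(s)\prod_iX_i^{s_i}\,\sfL(s_i,\Sigma_i)\,ds .
\]
We write $\|V\|$ for a $C^j$-norm, with $j$ large in terms of the fixed data.

\begin{prop}\label{key}
Let $\vartheta$ be small enough in terms of $m$. Suppose that $\sum n_i\le m+1$, that $Y_i\le q^{1+\vartheta}$ for all $i$, and that $|\bl|\le q^\vartheta$. Then
\[
\sum_{\Pi\in\mcF(q)}\omega_\Pi\,\chi_\bl(\Pi)D(\Pi)=\Ee(\chi_\bl D)+O(\|V\|\,q^{-1/4}).
\]
\end{prop}

We make two reductions. First, we may assume that $\sum n_i=m+1$. Indeed, we can append unramified Hecke characters with new and distinct infinity types. For each of them take $X_i=1$, and multiply $V$ by a function supported in $(1/2,2)$ and equal to $1$ at $1$. This changes neither $D$ nor the validity of \eqref{vanish}.

Second, we reorder the factors so that
\begin{equation}\label{order}
Y_1=\min_iY_i .
\end{equation}
We put $Y=\max_iY_i$ and normalize $\|V\|=1$.

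\subsection{A wave packet of Eisenstein series}
Let $Q\subset G_{m+1}$ be the standard parabolic subgroup of type $(n_1,\dots,n_r)$. Consider the section $f_s=\otimes_wf_{w,s}$ of $\Ind_Q^{G_{m+1}}(\otimes_i\Sigma_i|\det|^{s_i})$ defined as follows. Outside $S$ it is the normalized spherical section. At the places above $S$ we use Lemma \ref{kirillov}, so that the Whittaker function of $f_{v,s}$ restricts on $G(E_v)$ to $\mcW_v$ for finite $v$, and to $\mcW^0_\infty$ at infinity, for all $s$.

Put $\mathcal L(s)=\prod_{i<j}L^S(1+s_i-s_j,\Sigma_i\times\tilde\Sigma_j)$. By \eqref{vanish}, the function $\tilde V\mathcal L$ is entire and decays rapidly in vertical strips. Define
\[
\phi(g)=\int\tilde V(s)\mathcal L(s)\prod_iX_i^{s_i}\,f_s(g)\,ds,\qquad
\Phi(g)=\sum_{\gamma\in Q(E)\backslash G_{m+1}(E)}\phi(\gamma g).
\]
Place the contour where the Eisenstein series converges absolutely. By the Casselman--Shalika formula \cite[Ch.~7]{Sha}, the factor $\mathcal L(s)$ cancels the denominator of its Whittaker coefficient. By Shintani's formula and Cauchy's identity, the Whittaker coefficient of $\Phi$ therefore restricts on $G(\Aa_E)$ to $\mcW_D$, with $\mcW_\infty^0$ in place of $\mcW_\infty$.

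By Lemma \ref{kirillov}(a), the constant terms of $\Phi$ along proper standard parabolic subgroups vanish on $P_{m+1}(\Aa_E)$. So on this group $\Phi$ equals its Whittaker expansion.

Multiplying $D$ by $\chi_\bl$ amounts to convolving $\mcW_D$ with the Hecke operator whose Satake transform is $\chi_\bl$. Together with Lemma \ref{isolate}(3), this shows that
\begin{equation}\label{translates}
\Phi_{\chi_\bl D}(p)=\int\Phi(py)\,d\mu(y).
\end{equation}
Here $\mu$ is a measure on $G(\Aa_E)$ of total mass $\ll q^{O(1)\vartheta}$, supported on elements with $y_q=1$ and $\|y\|\ll q^{O(1)\vartheta}$.

\subsection{The size of the wave packet}
Let $g\in G_k(\Aa_E)$, and let $\mcV\subset E^k$ be a space of row vectors with basis $z_1,\dots,z_d$. Put
\[
H_g(\mcV)=\prod_w\|z_1g\wedge\dots\wedge z_dg\|_w .
\]
We use the maximum norm at finite places and the square of the Euclidean norm at infinity, so that $H_g(E^k)=|\det g|$. Let $\mathfrak m^-(g)$ and $\mathfrak m^+(g)$ be the first and last successive minima of $H_g$ on lines. By Minkowski's theorem,
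\[
H_g(\mcV)\gg\mathfrak m^-(g)^{d},\qquad |\det g|\ll\mathfrak m^+(g)^k .
\]

For $g\in G_{m+1}(\Aa_E)$ and $\gamma\in G_{m+1}(E)$, write the Iwasawa decomposition $\gamma g=n\diag(g_1,\dots,g_r)k$. Let $\mcV_i$ be the span of the last $n_i+\dots+n_r$ rows of $\gamma$. With the norms induced by $g$, the quotient $\mcV_i/\mcV_{i+1}$ is isometric to $E^{n_i}$ with the norms given by $g_i$. Set
\[
\mcN(\gamma g)=\prod_i\max\Big(Y_i\,\mathfrak m^+(g_i),\ \frac1{Y_i\,\mathfrak m^-(g_i)}\Big)\ge1 .
\]
Cusp forms decay rapidly in $\mathfrak m^+(g_i)/\mathfrak m^-(g_i)$. Shifting the contours in either direction gives rapid decay in $(X_i|\det g_i|)^{\pm1}$. So for any fixed $A$ and any fixed left-invariant differential operator $\partial$,
\begin{equation}\label{decay}
\partial\phi(\gamma g)\ll\delta_Q^{1/2}(\gamma g)\,\mcN(\gamma g)^{-A}.
\end{equation}

\begin{lemma}\label{majorant}
There are $A_0,C_0>0$, depending only on $m$, such that with $t=X|\det g|$,
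\[
\sum_{\gamma\in Q(E)\backslash G_{m+1}(E)}\delta_Q^{1/2}(\gamma g)\,\mcN(\gamma g)^{-A_0}\ll(Y/Y_1)^{C_0}\min(t,t^{-1}).
\]
\end{lemma}
\begin{proof}
Put $R=Y/Y_1$ and suppose that $\mcN(\gamma g)\le T$. All successive minima of all the $g_i$ then lie in $[(YT)^{-1},T/Y_1]$. Hence $t^{\pm1}\ll T^{O(1)}$ and $\delta_Q(\gamma g)\ll(RT)^{O(1)}$. Moreover
\[
\mathfrak m^-(g)\ge(YT)^{-1},\qquad H_g(\mcV_i)\ll(T/Y_1)^{\dim\mcV_i}.
\]
So each $\mcV_i$ is spanned by lines of height $\ll(RT)^{O(1)}\mathfrak m^-(g)$. There are $\ll(RT)^{O(1)}$ such lines, and therefore $\ll(RT)^{O(1)}$ such $\gamma$. Now sum dyadically over $T$.
\end{proof}

The loss $(Y/Y_1)^{C_0}$ will be recovered from the next lemma.

\begin{lemma}\label{short}
Let $g=u(x)hy$ with $x\in\Aa^m$, $h\in G(\Rr)G(\widehat\Zz)$ and $y\in G(\Aa_E)$. If $\partial\phi(\gamma g)\ne0$, then every non-zero $z\in\Zz^m$ satisfies
\[
|zh_\infty|^2\,\mcN(\gamma g)^2\gg\|y\|^{-O(1)}(Y_1Y)^{-1}.
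\]
\end{lemma}
\begin{proof}
Let $\mcV$ be the plane spanned by $e_{m+1}$ and $(z,0)$. Since $e_{m+1}g=e_{m+1}$, we have
\[
H_g(\mcV)=\prod_w\|zhy\|_w\ll\|y\|^{O(1)}|zh_\infty|^2 .
\]
In the other direction, $H_g(\mcV)$ is at least the product of the heights of the images of $\mcV\cap\mcV_i$ in $\mcV_i/\mcV_{i+1}$. The dimensions of these images add up to $2$.

Since $g\in P_{m+1}(\Aa_E)$, Lemma \ref{kirillov}(b) gives $e_{m+1}\notin\mcV_2$. So the image for $i=1$ is non-zero, and
\[
H_g(\mcV)\gg\mathfrak m^-(g_1)\min_i\mathfrak m^-(g_i)\ge(Y_1Y)^{-1}\mcN(\gamma g)^{-2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Fix $y$ as in \eqref{translates}. Let $c^y(\xi,h)$ be the Fourier coefficient of $x\mapsto\Phi(u(x)hy)$ on $(\Aa/\Qq)^m$. We may take $h\in G(\Rr)G(\widehat\Zz)$. This function of $x$ is then invariant under $d\widehat\Zz^m$, for an integer $d\ll\|y\|^{O(1)}$ prime to $q$. So the frequencies in \eqref{geom} are $\xi=qz/d$ with $z\in\Zz^m-\{0\}$.

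Integrating by parts and using \eqref{decay}, we get for any fixed $A$ and $B$
\[
c^y(\xi,h)\ll\|y\|^{O(1)B}(1+|\xi h_\infty|)^{-B}\sup_x{\sum_\gamma}'\delta_Q^{1/2}(\gamma g)\,\mcN(\gamma g)^{-A},\qquad g=u(x)hy .
\]
The dash restricts the sum to those $\gamma$ to which Lemma \ref{short} applies. For these,
\[
(1+|\xi h_\infty|)^{-2}\mcN(\gamma g)^{-2}\ll\|y\|^{O(1)}\,Y_1Y/q^2 .
\]
Take $B=2C_0+m+1$ and $A=A_0+2C_0$. We use the last inequality to the power $C_0$, and then Lemma \ref{majorant}. The powers of $Y_1$ cancel, and we obtain
\[
c^y(\xi,h)\ll\|y\|^{O(1)}\Big(\frac Yq\Big)^{2C_0}(1+|\xi h_\infty|)^{-m-1}\min(t,t^{-1}),\qquad t=X(\det h_\infty)^2 .
\]
By Siegel's mean value theorem, the average of $\sum_{z\ne0}(1+q|zh_\infty|/d)^{-m-1}$ over the lattices of a given covolume is
\[
\ll(d/q)^m|\det h_\infty|^{-1}=(d/q)^m(X/t)^{1/2}.
\]
We integrate against $dt/t$, and then over $y$. Since $X\le Y^{m+1}$ and $Y\le q^{1+\vartheta}$, this gives
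\[
\mcO(\chi_\bl D)\ll q^{O(1)\vartheta}X^{1/2}q^{-m}\ll q^{-(m-1)/2+O(1)\vartheta}.
\]

The polynomial $\chi_\bl D$ is supported on $|\bn|\ll q^{m+1+O(1)\vartheta}$, and $\|\chi_\bl D\|_q\ll X^{1/2}q^\vartheta$. As $m\ge2$, we can choose $\vartheta$ so that the support lies in $|\bn|<q^{2m}$ and both error terms in \eqref{RTF} are $O(q^{-1/4})$. None of the exponents depends on $\Pi_\infty^\circ$, so $\vartheta$ depends only on $m$. \qed

\medskip
The case $r=0$ of Proposition \ref{key} reads
\begin{equation}\label{orth}
\sum_{\Pi\in\mcF(q)}\omega_\Pi\,\chi_\bl(\Pi)=\Ee(\chi_\bl)+O(q^{-1/4})\qquad(|\bl|\le q^\vartheta).
\end{equation}
In particular $\sum\omega_\Pi\to1$. Since $L^S(1,\Pi,\As^-)>0$, it follows that $c_1/c_2>0$, so the weights $\omega_\Pi$ are positive.

\section{\bf Twisted Moments of Central Values}\label{secMoments}

\begin{thm}\label{twisted}
Under the assumptions of Theorem \ref{thmB}, and for $|\bl|\le q^\vartheta$,
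\[
\sum_{\Pi\in\mcF(q)}\omega_\Pi\,\chi_\bl(\Pi)\prod_iL^S(1/2+\alpha_i,\Pi\times\Sigma_i)
=\sum_{e\in\{\pm1\}^r}Z_\bl(e\alpha)\prod_{e_i=-1}\gamma_i(\alpha_i)+O(q^{-1/11}).
\]
\end{thm}

By Lemma \ref{euler}, the case $\chi_\bl=1$ is Theorem \ref{thmB}.

\begin{proof}
Put
\[
\mathcal G(s)=\prod_ie^{s_i^2-\alpha_i^2}\prod_{i<j}\frac{s_i^2-s_j^2}{\alpha_i^2-\alpha_j^2},\qquad
k(s)=\mathcal G(s)\prod_i\frac{\Gamma_{\Sigma_i}(s_i)}{\Gamma_{\Sigma_i}(\alpha_i)}\Big(\frac1{s_i-\alpha_i}+\frac{\eps(\Sigma_i)}{s_i+\alpha_i}\Big).
\]
The function $\mathcal G$ is even in each variable and $\mathcal G(\alpha)=1$. We apply the residue theorem and the functional equation in each variable. This shows that the product of $L$-values equals $D^*(\Pi)$, where
\[
D^*=\int_{\Re s_i=2}k(s)\prod_i\sfL(s_i,\Sigma_i)\,ds .
\]

Write $k=\Delta k_0$ with $\Delta(s)=\prod_{i<j}(s_i-s_j)$, and let $K_0$ be the inverse Mellin transform of $k_0$. Move each contour either far to the right or to $\Re s_i=C/\log q$, with $C$ a large constant. For $x_i\ge1/4$ and any fixed $j$ and $A$ this gives
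\[
(x\partial_x)^jK_0(x)\ll(\log q)^{O(1)}\prod_i(1+x_iq^{-n_i})^{-A}.
\]
Decompose $K_0$ by a smooth dyadic partition of unity, and apply $\Delta(-x\partial_x)$ to each piece. This writes $D^*$ as a sum of polynomials $D$ as in Section \ref{secOff}. Each $\tilde V$ is divisible by $\Delta$, so \eqref{vanish} holds.

The pieces with some $Y_i>q^{1+\vartheta}$ have total norm $O(q^{-1})$. Proposition \ref{key} applies to the $(\log q)^{O(1)}$ others. So the left side of the theorem equals
\[
\Ee(\chi_\bl D^*)+O(q^{-1/5})=\int_{\Re s_i=2}k(s)Z_\bl(s)\,ds+O(q^{-1/5}).
\]

The functions $L^S(s,\Sigma_i,\As^+)$ are holomorphic at $s=1$, and $\mathcal G$ vanishes on $s_i+s_j=0$ for $i\ne j$. By Lemma \ref{euler}, $\mathcal GZ_\bl$ is therefore holomorphic for $\Re s_i\ge-1/10$. Move all contours to $\Re s_i=C/\log q$, and then one at a time to $\Re s_i=-1/10$. The residues at $s_i=\pm\alpha_i$ give the main term. Each remaining integral contains a factor $q^{-n_i/10}$, and is $O(q^{-1/11})$.
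\end{proof}

\section{\bf Mollification and Non-Vanishing}\label{secMoll}

Let $\Sigma_1,\dots,\Sigma_r$ be as in Theorem \ref{thmA}. Put $\mathsf l=\log q$ and $o_i=(1-\eps(\Sigma_i))/2$.

\subsection{The mollifier}
Fix a smooth non-increasing function $\Omega$ which equals $1$ on $(-\infty,0]$ and $0$ on $[\vartheta/2r,\infty)$. For $\Re z>0$ let $\hat\Omega(z)=\int_\Rr\Omega(x)e^{zx}dx$. It decays rapidly on vertical lines. Define
\[
M=\prod_{i=1}^r\int\hat\Omega(z)\,\sfL(z/\mathsf l,\Sigma_i)^{-1}dz,
\]
where $\Re z$ is large. Both $M$ and $M^2$ are supported on $|\bl|\le q^\vartheta$, and have norm $\ll q^{\vartheta}$. So Theorem \ref{twisted} applies to them with error $o(1)$. Put
\[
\mathcal M(\Pi)=M(\Pi)\prod_i\mathsf l^{-o_i}\frac{d^{o_i}}{ds^{o_i}}L^S(s,\Pi\times\Sigma_i)\Big|_{s=1/2}.
\]
This is real by conjugate self-duality. If it is non-zero, then $\Pi$ is counted in Theorem \ref{thmA}.

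\begin{prop}\label{mollified}
We have $\sum\omega_\Pi\mathcal M(\Pi)\gg1$ and $\sum\omega_\Pi\mathcal M(\Pi)^2\ll1$.
\end{prop}
\begin{proof}
Let $j\in\{1,2\}$. List each $\Sigma_i$ exactly $j$ times, as $(\Sigma_a)_{a\le jr}$, and put
\[
R(s,z)=\Ee\Big(\prod_a\frac{\sfL(s_a,\Sigma_a)}{\sfL(z_a,\Sigma_a)}\Big).
\]
Let $R_0$ be the product over $i$ of
\[
\frac{s+z}{2z}\quad(j=1),\qquad\frac{(s+z)(s+z')(s'+z)(s'+z')}{4zz'(z+z')(s+s')}\quad(j=2),
\]
in the variables attached to $\Sigma_i$. By Lemma \ref{euler}, $R/R_0$ is holomorphic at the origin. Its value there is $1$, because $R(s,s)=R_0(s,s)=1$.

Take the separated shifts $\alpha_a/\mathsf l$ with $|\alpha_a|=a$. By Theorem \ref{twisted} and analytic continuation in the shifts,
\begin{multline*}
\sum_\Pi\omega_\Pi M(\Pi)^j\prod_aL^S\Big(\frac12+\frac{\alpha_a}{\mathsf l},\Pi\times\Sigma_a\Big)\\
=\sum_e\prod_{e_a=-1}\gamma_a\Big(\frac{\alpha_a}{\mathsf l}\Big)\int_{\Re z_a=2r+1}R\Big(\frac{e\alpha}{\mathsf l},\frac z{\mathsf l}\Big)\prod_a\hat\Omega(z_a)\,dz+o(1).
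\end{multline*}
On these contours every $L$-function involving $z$ converges absolutely, so $R\ll\mathsf l^{O(1)}$. We may therefore restrict to $|z_a|\le\mathsf l^{1/2}$. As $R_0$ is homogeneous of degree zero, we may then replace $R(e\alpha/\mathsf l,z/\mathsf l)$ by $R_0(e\alpha,z)$, with error $o(1)$.

For $j=2$ the result is $O(1)$, and Cauchy's formula in the $\alpha_a$ gives the second claim.

For $j=1$ put $\beta=\int_0^\infty\Omega(x)\,dx>0$. We have $\int\hat\Omega(z)\,dz=1$ and $\int\hat\Omega(z)\,dz/z=\beta$. By \eqref{gamma}, the result is
\[
\prod_i\Big(\frac{1+\beta\alpha_i}2+\eps(\Sigma_i)\,e^{-2n_i\alpha_i}\frac{1-\beta\alpha_i}2\Big)+o(1).
\]
Cauchy's formula gives $\sum\omega_\Pi\mathcal M(\Pi)=\prod_i(\beta+n_i)^{o_i}+o(1)$.
\end{proof}

By Cauchy--Schwarz there is $c_3>0$ such that, for large $q$,
\begin{equation}\label{harmonic}
\sum_{\mathcal M(\Pi)\neq0}\omega_\Pi\ge c_3 .
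\end{equation}

\subsection{The adjoint $L$-value}
We now show that, for most $\Pi$, the value $L^S(1,\Pi,\As^-)$ is governed by the primes up to $x=q^{\vartheta/4}$. No information on zeros is used. The lower bound comes from the positivity of the coefficients of $L(s,\Pi\times\tilde\Pi)$ and from the abundance of smooth numbers.

Let $a^\pm(p)$ be the $p$-th coefficient of $L^S(s,\Pi,\As^\pm)$. It equals $\operatorname{tr}t_w\operatorname{tr}t_{\bar w}$ if $p=w\bar w$, and $\pm\operatorname{tr}t_p$ if $p$ is inert. It is real and bounded by $m^2$, and
\[
\Ee(a^+(p))=1,\qquad\Ee(a^-(p))=\eta(p).
\]
With $p$ running over primes outside $S$, put
\[
A^\pm=\sum_{p\le x}\frac{a^\pm(p)}p,\qquad B=\sum_{\sqrt x<p\le x}\frac{a^+(p)+a^-(p)}p .
\]

\begin{lemma}\label{adjoint}
For $\Pi\in\mcF(q)$ we have $L^S(1,\Pi,\As^-)\ll e^{A^-}$. If $B\ge1/2$, then also $L^S(1,\Pi,\As^-)\gg e^{A^-}$.
\end{lemma}
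\begin{proof}
On the line $\Re s=1+1/\mathsf l$, the Euler product gives
\[
\log|L^S(s,\Pi,\As^\pm)|=A^\pm+O\big(\log(2+|s-1|\mathsf l)\big).
\]
Let $F^-(s)=L^S(s,\Pi,\As^-)$ and $F^+(s)=(s-1)\mathsf l\,L^S(s,\Pi,\As^+)$. For a large constant $C$, the function
\[
F^\pm(s)\,e^{(s-1)^2}\big(2+(1-s)\mathsf l\big)^{-C}
\]
is $\ll e^{A^\pm}$ on this line, and $\ll q^{O(1)}$ on $\Re s=3/4$. Since $A^\pm\ll\log\mathsf l$, the three lines theorem gives
\begin{equation}\label{upper}
L^S(1,\Pi,\As^-)\ll e^{A^-},\qquad\Res_{s=1}L^S(s,\Pi,\As^+)\ll e^{A^+}/\mathsf l .
\end{equation}

Write $L^{S'}(s,\Pi\times\tilde\Pi)=\sum_kb(k)k^{-s}$, with residue $\mathcal R$ at $s=1$. The $b(k)$ are multiplicative and non-negative, and $b(p)=a^+(p)+a^-(p)$. Let $U=x^{j/2}$, for a large fixed integer $j$. Shifting a contour to $\Re s=3/4$ gives
\[
\sum_k\frac{b(k)}k\big(e^{-k/U^3}-e^{-k/U}\big)=2\mathcal R\log U+O(q^{-1}).
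\]
On the left keep only the integers $k=k_0p_1\cdots p_j$, where the $p_i\in(\sqrt x,x]$ are distinct primes, and $k_0\le U$ is squarefree with all its prime factors at most $\sqrt x$. These $k$ lie in $[U,U^3]$, where the weight is $\gg1$.

If $B\ge1/2$, the sum over the $p_i$ is $\gg1$. Without the restriction $k_0\le U$, the sum over $k_0$ would be
\[
\prod_{p\le\sqrt x}\Big(1+\frac{b(p)}p\Big)\asymp e^{A^++A^-}.
\]
By Rankin's trick with exponent $1/\log x$, the terms $k_0>U$ make up a fraction $O(e^{-j/2})$ of this. Hence $\mathcal R\gg e^{A^++A^-}/\mathsf l$. Now divide by the second bound in \eqref{upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
The functional $\Ee$ is multiplicative over distinct rational primes. So \eqref{orth} gives
\[
\sum\omega_\Pi(A^-)^2\ll1,\qquad\sum\omega_\Pi(B-\log2)^2=o(1).
\]
By Chebyshev's inequality, $A^-=O(1)$ and $B\ge1/2$ outside a set of $\omega$-mass at most $c_3/2$. Outside this set, Lemma \ref{adjoint} gives $\omega_\Pi\ll q^{-m}$. Then \eqref{harmonic} shows that $\mathcal M(\Pi)\neq0$ for $\gg q^m$ members of $\mcF(q)$.

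It remains to prove that $|\mcF(q)|\ll q^m$. By Lemma \ref{adjoint}, it suffices to show that $\sum\omega_\Pi e^{A^-}\ll1$. Let $z=\mathsf l^{m^2}$, and write $A^-=A_1+A_2$ according as $p\le z$ or $p>z$.

The sum $A_2$ has mean $o(1)$ and variance $O(1/z)$. So the set on which $A_2>1$ has mass $O(1/z)$. This set contributes $O(1)$, because $e^{A^-}\ll z$ always.

Finally, $e^{A_1}\asymp\prod_{2m^2<p\le z}(1+a^-(p)/p)$. Expand this product as a sum over squarefree integers $k$. By Rankin's trick with exponent $1/\log z$, the terms with $k>q^{\vartheta/2}$ have total norm $o(1)$. By \eqref{orth}, the average of the product is therefore
\[
\prod_{2m^2<p\le z}\Big(1+\frac{\eta(p)}p\Big)+o(1)\ll1 .\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thmPicard}}
The level of the newform is prime to $D_E$, so $\Sigma=\pi'_E$ is cuspidal. It is tempered by Deligne's theorem. It is conjugate symplectic, because $L^S(s,\Sigma,\As^-)$ is the product of $\zeta^S(s)$ and a twisted symmetric square $L$-function. So Theorem \ref{thmA} applies with $m=3$, $r=1$ and $n_1=2$.

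The central character of $\Sigma$ is trivial. By \eqref{localsign}, all finite places contribute $1$ to the root number. The archimedean place contributes
\[
\prod_i\operatorname{sgn}\Big(a_i+\frac{k-1}2\Big)\operatorname{sgn}\Big(a_i-\frac{k-1}2\Big)=(-1)^t.\tag*{\qed}
\]

\appendix
\section{\bf Sections with a Prescribed Kirillov Function}

Let $F$ be a completion of $E$, and let $\tau_i$ be irreducible generic representations of $G_{n_i}(F)$, with $\sum n_i=n+1$. Put $I_s=\Ind_Q^{G_{n+1}}(\otimes_i\tau_i|\det|^{s_i})$. For $f\in I_s$, let $W(f)$ be the Whittaker function given by Jacquet's integral, which is entire in $s$.

\begin{lemma}\label{kirillov}
Let $\mcW\in C_c^\infty(N_{n+1}\backslash P_{n+1},\psi)$. There is an entire section $f_s\in I_s$ with $W(f_s)|_{P_{n+1}}=\mcW$ for all $s$. In vertical strips, each seminorm of $f_s$ in the compact picture grows polynomially. If $F$ is non-archimedean, $f_s$ is fixed by an open subgroup independent of $s$, and:
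\begin{enumerate}
\item[(a)] every $P_{n+1}$-translate of $f_s$ maps to zero in the Jacquet module of every proper standard parabolic subgroup;
\item[(b)] $f_s(g)=0$ if $e_{n+1}$ lies in the span of the last $n+1-n_1$ rows of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The non-archimedean case.} Let $\mathcal I$ be the module of sections which are Laurent polynomials in the $|\varpi|^{s_i}$. By \cite[\S3]{BZ}, there is a canonical $P_{n+1}$-embedding
\[
C_c^\infty(N_{n+1}\backslash P_{n+1},\psi)\otimes\mathcal I_{N_{n+1},\psi}\longrightarrow\mathcal I .
\]
Its composite with the map $f\mapsto(p\mapsto[pf])$ is the natural inclusion. Choose $f^*\in\mathcal I$, supported in the open Bruhat cell, with $W(f^*_s)(1)=1$. Let $f$ be the image of $\mcW\otimes[f^*]$. Then $W(f_s)|_{P_{n+1}}=\mcW$.

The module $C_c^\infty(N_{n+1}\backslash P_{n+1},\psi)$ is irreducible, and its Jacquet modules vanish. This gives (a). The set in (b) is stable under $P_{n+1}$, and is a union of Bruhat cells other than the open one. So the restriction of $I_s$ to this set has no $(N_{n+1},\psi)$-coinvariants \cite{Rod}. By exactness, our irreducible module maps to zero in it. This gives (b).

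\emph{The case $F=\Cc$.} By induction in stages, $I_s$ is a principal series $I(\nu_1,\dots,\nu_{n+1})$. We construct, by induction on $n$, a linear map $\mathcal K_\nu$ with $W(\mathcal K_\nu\mcW)|_{P_{n+1}}=\mcW$. It will be entire in $\nu$, and continuous with polynomial bounds in vertical strips. The case $n=0$ is trivial.

Let $\nu'=(\nu_2,\dots,\nu_{n+1})$. For $y\in G_n(\Cc)$ and $\xi\in\Cc^n-\{0\}$, choose $h_\xi$ with $e_nh_\xi=\xi$, and put
\[
f'_{y,\xi}=h_\xi^{-1}\cdot\mathcal K_{\nu'}\big[p\mapsto|\det ph_\xi|^{-1/2}\,\mcW(ph_\xi y)\big]\in I(\nu').
\]
We choose $h_\xi$ locally smoothly in $\xi$, and patch the results by a partition of unity. Then
\begin{equation}\label{indstep}
W(f'_{y,e_nh})(h)=|\det h|^{-1/2}\,\mcW(hy)\qquad(h\in G_n(\Cc)).
\end{equation}
For $y$ in a compact set, $f'_{y,\xi}$ vanishes for $\xi$ outside a compact subset of $\Cc^n-\{0\}$.

Fix $\varphi\in C_c^\infty(G_n(\Cc))$ of integral $1$. Define an $I(\nu')$-valued Schwartz function on the $n\times(n+1)$ matrices $(y,x)$ by
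\[
\Theta(y,x)=\varphi(y)\,\nu_1(\det y)^{-1}|\det y|^{-n/2}\int_{\Cc^n}f'_{y,\xi}\,\psi(\xi x)\,d\xi .
\]
Form the Godement section (cf.\ \cite[\S7]{Jac})
\[
f(g)=\nu_1(\det g)|\det g|^{n/2}\int_{G_n(\Cc)}\Theta\big((0,h)g\big)(h^{-1})\,\nu_1(\det h)|\det h|^{(n+1)/2}\,dh .
\]
For $g$ in a compact set, $h^{-1}$ is bounded on the support of the integrand. So the integral converges for all $\nu$, and it defines an element of $I(\nu)$ with the required bounds.

Let $\nu$ be sufficiently dominant and $g\in G_n(\Cc)$. In Jacquet's integral for $W(f)(g)$, write the unipotent variable as $n'u(x)$ with $n'\in N_n$, and absorb $n'$ into $h$. The $n'$-integral becomes Jacquet's integral for $I(\nu')$, and the $x$-integral is a Fourier inversion. Up to a sign independent of $s$, we obtain
\[
W(f)(g)=\int\varphi(hg)\,|\det h|^{-1/2}\,W(f'_{hg,\,e_nh^{-1}})(h^{-1})\,dh=\mcW(g),
\]
by \eqref{indstep}. The identity extends to all $\nu$ by analytic continuation. We take $\mathcal K_\nu\mcW=\pm f$.
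\end{proof}

\renewcommand\refname{\bf References}
\begin{thebibliography}{CFKRS}
\bibitem[Art]{Art} J. Arthur, \emph{A Paley--Wiener theorem for real reductive groups}, Acta Math. 150 (1983).
\bibitem[BZ]{BZ} I. N. Bernstein, A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'ENS 10 (1977).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem[Car]{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein, N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[CS]{CS} J. B. Conrey, N. C. Snaith, \emph{Applications of the $L$-functions ratios conjectures}, Proc. London Math. Soc. 94 (2007).
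\bibitem[DJN]{DJN} J. Dobrowolski, S. Jana, R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.
\bibitem[Duk]{Duk} W. Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. 119 (1995).
\bibitem[Fli]{Fli} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).
\bibitem[FZ]{FZ} Y. Flicker, D. Zinoviev, \emph{On poles of twisted tensor $L$-functions}, Proc. Japan Acad. 71 (1995).
\bibitem[GS]{GS} S. Gelbart, F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).
\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).
\bibitem[Jac]{Jac} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).
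\bibitem[JN1]{JN1} S. Jana, R. Nunes, \emph{Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.
\bibitem[JN2]{JN2} S. Jana, R. Nunes, \emph{Moments of $L$-functions via a relative trace formula}, arXiv:2309.06461.
\bibitem[KM]{KM} E. Kowalski, Ph. Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).
\bibitem[KMV]{KMV} E. Kowalski, Ph. Michel, J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).
\bibitem[Mat]{Mat} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).
\bibitem[MO]{MO} N. Matringe, O. Offen, \emph{Gamma factors, root numbers, and distinction}, Canad. J. Math. 70 (2018).
\bibitem[MRY]{MRY} Ph. Michel, D. Ramakrishnan, L. Yang, \emph{Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values}, arXiv:2309.08490.
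\bibitem[Nel1]{Nel1} P. Nelson, \emph{Spectral aspect subconvex bounds for $U_{n+1}\times U_n$}, Invent. Math. 232 (2023).
\bibitem[Nel2]{Nel2} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem[NV]{NV} P. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\bibitem[Ree]{Ree} M. Reeder, \emph{Old forms on $\GL_n$}, Amer. J. Math. 113 (1991).
\bibitem[Rod]{Rod} F. Rodier, \emph{Whittaker models for admissible representations of reductive $p$-adic split groups}, Proc. Sympos. Pure Math. 26 (1973).
\bibitem[Rog]{Rog} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123, 1990.
\bibitem[Sha]{Sha} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS Colloquium Publ. 58, 2010.
\bibitem[WW]{WW} H. Wang, S. Wang, \emph{Non-vanishing of central $\GL_3$ $L$-values in the level aspect}, arXiv:2611.17891.
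\bibitem[Yan]{Yan} L. Yang, \emph{Relative trace formula and $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2303.02225.
\bibitem[You]{You} M. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. 173 (2011).
\bibitem[Zha]{Zha} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).
\end{thebibliography}

\end{document}
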